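\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Rec}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\diam}{\operatorname{diam}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt,topsep=4pt}

\title[Metric products]{Metric Products:\\ Orthogonal Cuts and Ulam's Square Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 51F99, 54E40; Secondary 53C23, 52A07, 37A20}
\keywords{metric product, de Rham decomposition, orthogonal cut, recombination,
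Scottish Book, measurable matching}

\begin{document}

\begin{abstract}
A product decomposition of a metric space acts as an orthogonal projection
for an indefinite inner product. For a complete space we show that two such
projections commute outside a Hilbert factor. Every complete metric space is
therefore, in a unique way, the product of a Hilbert space, a family of
irreducible spaces and a diffuse remainder. Ulam asked in the Scottish Book
whether metric spaces with isometric squares are isometric. Fournier's
counterexample uses incomplete spaces. For complete spaces the answer is yes
whenever the diffuse remainder is bounded. This covers all compact, locally
compact, bounded and finite-dimensional spaces. In general the answer is no,
already for closed convex subsets of a separable Hilbert space.
\end{abstract}
\maketitle

\section{What a second product structure forces}

Give a product of metric spaces the metric $d^2=d_1^2+d_2^2$, and write
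$\cong$ for isometry. Problem~77(b) of the Scottish Book, posed by Ulam,
asks whether
\begin{equation}\label{eq:ulam}
 A\times A\cong B\times B\quad\Longrightarrow\quad A\cong B
\end{equation}
\cite{Scottish}. Fournier observed that a rotation by $\pi/4$ carries
$\mathbb Q^2$ onto $(\sqrt2\,\mathbb Q)^2$, so the implication fails without
completeness \cite{Fournier}. Does it hold for complete spaces, or at least
for compact ones? To our knowledge both cases have remained open.

Earlier positive results restrict the geometry. Kelly studied finite spaces
\cite{Kelly}, and Moszy\'nska studied compact subsets of Euclidean space
\cite{Moszynska}. Uniqueness of the decomposition into a Euclidean factor and
irreducible factors is due to de Rham for simply connected complete
Riemannian manifolds \cite{deRham}. Eschenburg and Heintze removed simple
connectivity \cite{EH}. Foertsch and Lytchak proved it for geodesic spaces of
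finite affine rank, which need not be complete \cite{FL}. The closest result
for arbitrary complete spaces is that of Foertsch, Lytchak and Soultanis. They
split off, uniquely, a Hilbert space whose complement has no line factor
\cite{FLS}. It remains to understand the decompositions of that complement.

Fournier's rotation is also the rotation in the Kac--Bernstein theorem, and
our method comes from that side. Zhao \cite{Zhao}, extending a theorem of
Courtade, studies laws that split into independent parts along several
orthogonal projections, called cuts. He iterates the recombination
$(x,y)\mapsto Px+(I-P)y$ along a binary tree, whose leaves conserve squared
length. The part on which the cuts fail to commute is forced to be Gaussian.
The commuting part separates into common eigenspaces and a diffuse remainder
\cite[Theorems~3.1, 3.9 and~7.1]{Zhao}. We take from that paper the cuts, the
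tree and this threefold division.

A metric space comes with neither a linear structure nor a measure. Squared
distances supply a linear structure, but its inner product is indefinite.
Positivity is recovered from the tree, since every leaf is the difference of
two points of the space. This gives a spectral theorem for the angle between
two cuts. Recombination then shows that the noncommuting part is a Hilbert
space (Theorem~\ref{thm:two}). Consequently every complete metric space has a
unique decomposition
\[
 X\cong H\times\bigoplus_{i\in I}(X_i,o_i)\times D
\]
with $H$ a Hilbert space, each $X_i$ irreducible and not a line, and $D$
without irreducible factors (Theorem~\ref{thm:derham}).

For complete spaces the implication \eqref{eq:ulam} holds whenever the
diffuse factor $D$ of $A$ is bounded (Theorem~\ref{thm:roots}). The diffuse
part is where the analogy with independence ends: it need not be Hilbertian.
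An unbounded diffuse factor can record a matching problem that has a
fractional solution and no measurable integral one. This produces two closed
convex subsets of Hilbert space for which \eqref{eq:ulam} fails
(Theorem~\ref{thm:counter}).

\medskip
\begin{center}{\bfseries Questions from the literature and where they are settled}\end{center}
\begingroup\small
\newcommand{\qrow}[3]{\par\smallskip\noindent\textbf{#1}\enspace #2\enspace
{\footnotesize\textit{Proof} #3.}\par}
\qrow{Ulam, Problem 77(b) \cite{Scottish}, for compact spaces.}
{Yes, for every power. The same holds for complete spaces that are bounded,
locally compact or of finite topological dimension.}
{\ref{cor:nodiffuse}, \ref{thm:roots}}
\qrow{Ulam, Problem 77(b) \cite{Scottish}, for complete spaces.}
{No. The counterexample is separable and geodesic, and it is convex in a
Hilbert space.}{\ref{thm:counter}}
\qrow{The de Rham theorem beyond \cite{FL,FLS}.}
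{Any two decompositions of a complete space have a common refinement outside
a Hilbert factor. No geodesic or dimension hypothesis is needed.}
{\ref{thm:two}, \ref{thm:derham}}
\qrow{Cancellation, which fails for general spaces \cite{Herburt}.}
{It holds among bounded complete spaces.}{\ref{prop:bounded}}
\endgroup

\section{Product decompositions as orthogonal cuts}

All metric spaces are nonempty, and isometries are onto. On the finitely
supported signed measures of total mass zero on $X$, consider Schoenberg's
form \cite{Schoenberg}
\[
 \langle\mu,\nu\rangle=-\tfrac12\iint d(x,y)^2\,d\mu(x)\,d\nu(y).
\]
Let $V=V(X)$ be the quotient by its radical, and put
$q(v)=\langle v,v\rangle$. Fix $o\in X$ and identify $x$ with the class of
$\delta_x-\delta_o$. Then $o=0$, the set $X$ spans $V$, and
\begin{equation}\label{eq:form}
 q(x-y)=d(x,y)^2,\qquad
 2\langle x,y\rangle=d(o,x)^2+d(o,y)^2-d(x,y)^2 .
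\end{equation}
The form is nondegenerate and in general indefinite. It is nonnegative on
$X-X$. By \eqref{eq:form}, the function $x\mapsto\langle x,w\rangle$ is
continuous on $X$ for each $w\in V$.

These properties determine $V$. If $X$ contains the origin of another
nondegenerate space, spans it and satisfies \eqref{eq:form}, then
$\mu\mapsto\int x\,d\mu$ identifies $V$ with that space. In particular, for a
subset of a Hilbert space containing zero, $V$ is its linear span. An isometry
$\phi:X\to X'$ has a linear part $U:V(X)\to V(X')$. This is the
form-preserving bijection with $U(x-y)=\phi(x)-\phi(y)$.

Let $\Rec$ be the set of linear maps $T$ on $V$ that recombine $X$, meaning
\[
 y+T(x-y)\in X\qquad(x,y\in X).
\]
Such a map sends $X$ into $X$ and $X-X$ into $X-X$. A \emph{cut} is a
self-adjoint idempotent in $\Rec$. These notions do not depend on $o$, and the
linear part of an isometry conjugates cuts to cuts. For cuts write $P\le R$ if
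$PR=P$, and call them orthogonal if $PR=0$.

\begin{lemma}[Cuts and products]\label{lem:cuts}
The set $\Rec$ contains $0$ and $I$, and
\begin{equation}\label{eq:rule}
 T,S_1,S_0\in\Rec\quad\Longrightarrow\quad TS_1+(I-T)S_0\in\Rec .
\end{equation}
In particular it is closed under products and under $T\mapsto I-T$. A cut $P$
gives an isometry $X\cong PX\times(I-P)X$, and every product decomposition of
$X$ arises in this way. The cuts of $PX$ are the restrictions of the cuts
$R\le P$.
\end{lemma}
\begin{proof}
For \eqref{eq:rule}, recombine the two points $y+S_1(x-y)$ and $y+S_0(x-y)$
by $T$. If $P$ is a cut, then $x\mapsto(Px,(I-P)x)$ preserves distances by
orthogonality. It is onto because $Px+(I-P)y\in X$.

Conversely let $X=A\times A'$ and $o=(a_0,a_0')$. By \eqref{eq:form} the inner
product of two points is the sum of the inner products of their components.
Thus $(a,a')-(a,a_0')-(a_0,a')$ is orthogonal to $X$, and so it vanishes. The
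spans of $A\times\{a_0'\}$ and $\{a_0\}\times A'$ are orthogonal and have sum
$V$. They meet only in zero, by nondegeneracy. The projection onto the first
is a cut which induces the given decomposition. Finally the form is
nondegenerate on the orthogonal summand $PV$, so $V(PX)=PV$. The last
assertion follows by extending cuts of $PX$ by zero.
\end{proof}

It follows that products of commuting cuts and sums of orthogonal cuts are
cuts. Each factor $PX$ is closed, being the image of a $1$-Lipschitz
retraction. If $\phi$ is an isometry with linear part $U$ and $P'=UPU^{-1}$,
then $Px\mapsto P'\phi(x)$ is an isometry between the corresponding factors.

For pointed spaces let $\bigoplus_i(X_i,o_i)$ be the space of families $(x_i)$
with $\sum_i d(x_i,o_i)^2<\infty$, with the $\ell^2$ metric.

\begin{lemma}[Limits of recombinations]\label{lem:limit}
Let $X$ be complete.
\begin{enumerate}
\item Suppose a net $(T_\alpha)$ in $\Rec$ satisfies
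$q((T_\alpha-T_\beta)v)\to0$ for every $v\in X-X$. Then there is $T\in\Rec$
such that $y+T_\alpha(x-y)\to y+T(x-y)$ in $X$, and
$\langle T_\alpha v,w\rangle\to\langle Tv,w\rangle$ for all $v,w\in V$.
If the $T_\alpha$ are self-adjoint, so is $T$, and $T$ commutes with every
self-adjoint map that commutes with all $T_\alpha$.
\item Every commuting family of cuts has a least upper bound. For a pairwise
orthogonal family $(P_i)$ with least upper bound $P$, one has
$PX\cong\bigoplus_i(P_iX,0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The points $y+T_\alpha(x-y)$ form a Cauchy net, with some limit
$z(x,y)\in X$. Their inner products with each $w\in V$ converge as well. Taking
$y=0$ and using linearity, every $T_\alpha v$ has a weak limit in $V$. It is
unique by nondegeneracy. Call it $Tv$. Then $z(x,y)=y+T(x-y)$. The last two
assertions of (i) pass to weak limits.

For (ii), the finite joins of the family form an increasing net of cuts
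$P_\alpha$. For $v\in X-X$ and $\alpha\le\beta$,
\[
 0\le q((P_\beta-P_\alpha)v)=q(P_\beta v)-q(P_\alpha v),\qquad
 q(P_\beta v)\le q(v).
\]
So the net of points $y+P_\alpha(x-y)$ is Cauchy, and (i) gives a
self-adjoint $P\in\Rec$. We have $PP_\alpha=P_\alpha$, whence $P^2=P$. If a
cut $R$ dominates every $P_\alpha$, then $RP=P$. In the orthogonal case the map
$x\mapsto(P_ix)_i$ preserves distances on $PX$. Its image is complete and
contains the finitely supported families, so it is onto.
\end{proof}

\section{Where can two cuts fail to commute?}

For two projections of a Hilbert space, the operator $Z=(P-Q)^2$ describes the
angles between their ranges \cite{Halmos}. Its kernel and the kernel of $I-Z$
carry the commuting part. The same description holds for any complete metric
space. For projections in Banach spaces satisfying an $\ell^p$ norm identity,
the corresponding theory is developed in \cite{Behrends}.

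\begin{theorem}[The Hilbert factor forced by two cuts]\label{thm:two}
Let $P,Q$ be cuts of a complete metric space $X$, and put $Z=(P-Q)^2$. There
are pairwise orthogonal cuts $E_0,E_1,E$ with sum $I$, commuting with $P$ and
$Q$, with the following properties.
\begin{enumerate}
\item $P=Q$ on $E_0V$, and $P=I-Q$ on $E_1V$.
\item $EX=EV$ is a Hilbert space, and $Z(I-Z)$ is injective on it.
\end{enumerate}
In particular $P$ and $Q$ commute if and only if $E=0$.
\end{theorem}
\begin{proof}
\emph{The cut tree.} Put $P_1=P$, $P_0=I-P$, $Q_1=Q$ and $Q_0=I-Q$. Direct
multiplication shows that $Z$ commutes with $P$ and $Q$, and that
\begin{equation}\label{eq:halmos}
 P_aQ_bP_a=Z_{ab}P_a,\qquad Q_bP_aQ_b=Z_{ab}Q_b,\qquad
 Z_{ab}=\begin{cases}I-Z,&a=b,\\ Z,&a\ne b.\end{cases}
\end{equation}
Thus $Z=P_1(Q_0P_1)+P_0(Q_1P_0)$ belongs to $\Rec$ by \eqref{eq:rule}.

Take $v\in X-X$ and split it alternately by $P$ and $Q$. A leaf of the
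resulting binary tree is $Wv$, where $W=\cdots P_{a_2}Q_{a_1}P_{a_0}$ has
letters $a_0,\ldots,a_n$. Let $j$ be the number of indices with
$a_k\ne a_{k+1}$. Applying \eqref{eq:halmos} from the middle outwards gives
\[
 W^*W=Z^j(I-Z)^{n-j}P_{a_0},
\]
where $W^*$ is the reversed word. Since $W\in\Rec$, the leaf lies in $X-X$,
so $q(Wv)\ge0$. Add the leaves for the patterns $(a_k)$ and $(1-a_k)$. This
gives
\[
 \langle Z^j(I-Z)^{n-j}v,v\rangle\ge0\qquad(0\le j\le n).
\]
By Hausdorff's moment theorem there is a finite positive measure $\mu_v$ on
$[0,1]$ with $\langle f(Z)v,v\rangle=\int f\,d\mu_v$ for all polynomials $f$.
For $x,y\in X$ put $\mu_{x,y}=\frac12(\mu_x+\mu_y-\mu_{x-y})$. By
bilinearity, every pair $v,w\in V$ has a finite signed measure $\mu_{v,w}$
with
\begin{equation}\label{eq:spectral}
 \langle f(Z)v,w\rangle=\int f\,d\mu_{v,w}
\end{equation}
for all polynomials $f$.

\emph{Three limits.} Suppose polynomials $f_n$ take values in $[0,1]$ on
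$[0,1]$, converge pointwise there to $f$, and satisfy $f_n(Z)\in\Rec$. For
$v\in X-X$,
\[
 q\big((f_n(Z)-f_m(Z))v\big)=\int(f_n-f_m)^2\,d\mu_v\longrightarrow0 .
\]
Lemma~\ref{lem:limit} gives a self-adjoint limit $T\in\Rec$ which commutes
with $P$ and $Q$, and $\langle Tv,w\rangle=\int f\,d\mu_{v,w}$.

Apply this first to $(1-z)^n$ and $z^n$, and call the limits $E_0$ and $E_1$.
They correspond to $\one_{\{0\}}$ and $\one_{\{1\}}$. Next define $m_0=0$ and
$m_{n+1}=z(1-m_n)+(1-z)m_n$. Each $m_n(Z)$ lies in $\Rec$ by \eqref{eq:rule},
and $m_n(z)=\frac12(1-(1-2z)^n)$. The polynomials $m_{2n}$ converge to
$\frac12\one_{(0,1)}$. With $E=I-E_0-E_1$ we obtain
\begin{equation}\label{eq:half}
 \tfrac12E\in\Rec .
\end{equation}

Since $Z(I-Z)^n=(I-Z)^n-(I-Z)^{n+1}$, passage to the weak limit gives
$ZE_0=0$. Hence $(I-Z)^nE_0=E_0$ and $Z^nE_0=0$, so $E_0^2=E_0$ and
$E_1E_0=0$. In the same way $(I-Z)E_1=0$ and $E_1^2=E_1$. Thus $E_0$, $E_1$
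and $E$ are pairwise orthogonal cuts. For $x\in E_0X$ the points $Px,Qx$ of
$X$ have squared distance $\langle Zx,x\rangle=0$, so they coincide. On $E_1X$
use $I-Z=(P_1-Q_0)^2$. This proves (i).

\emph{Positivity on the remainder.} Put $Y=EX=X\cap EV$. By \eqref{eq:half}
it contains the midpoint $(x+y)/2$ of any two of its points, and it contains
zero. Let $v=\sum c_ix_i$ with $x_i\in Y$ and dyadic rational $c_i$. Choose
$k$ with $2^k\ge\sum|c_i|$. Then $\sum2^{-k}c_i^+x_i$ and $\sum2^{-k}c_i^-x_i$
are dyadic convex combinations of points of $Y$. So $2^{-k}v\in Y-Y$ and
$q(v)\ge0$. Approximating real coefficients gives $q\ge0$ on $EV$. The form is
nondegenerate on $EV$, hence positive definite by Cauchy--Schwarz.

Let $H$ be the completion of $EV$. The set $Y$ is complete, so it is a closed
convex subset of $H$ with dense span. The maps $P,Q$ extend to orthogonal
projections of $H$. For $x\in Y$ the spectral measure of $Z$ at $x$ is
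$\mu_x$. It has no atom at $0$ or $1$, because $E_0x=E_1x=0$. Therefore
$K=Z(I-Z)$ is injective on $H$.

\emph{Absence of a boundary.} We have $K\in\Rec$ by Lemma~\ref{lem:cuts}. We
claim that $-K\in\Rec$ too. Since $P_0P_1=0$, one has
$P_0Q_0P_1=-P_0Q_1P_1$ and $P_1Q_0P_0=-P_1Q_1P_0$. Then \eqref{eq:halmos}
gives
\[
 P_1(Q_1P_0Q_0P_1)+P_0(Q_1P_1Q_0P_0)=-KP_1-KP_0=-K,
\]
and the claim follows from \eqref{eq:rule}. Hence $y\pm K(x-y)\in Y$ for all
$x,y\in Y$.

Suppose $w\in H$ and $s=\sup_{y\in Y}\langle y,w\rangle<\infty$. Choose
$y_n\in Y$ with $\langle y_n,w\rangle\to s$. For every $x\in Y$,
\[
 |\langle K(x-y_n),w\rangle|\le s-\langle y_n,w\rangle\longrightarrow0 .
\]
Comparison with the case $x=0$ gives $\langle x,Kw\rangle=0$. Thus $Kw=0$,
and so $w=0$. A closed convex set contained in no closed half-space is the
whole space. Hence $Y=H$, which proves (ii).

If $E=0$, the cuts commute by (i). If they commute, then $Z$ is idempotent and
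$K=0$, so $E=0$ by (ii).
\end{proof}

In terms of products, suppose $X=A\times A'=B\times B'$. Splitting $E_0$ and
$E_1$ by $P$ gives
\[
 X\cong H\times X_{11}\times X_{10}\times X_{01}\times X_{00},\quad
 A\cong PH\times X_{11}\times X_{10},\quad
 B\cong QH\times X_{11}\times X_{01}.
\]
Fournier's two cuts of $\mathbb Q^2$ show that completeness is needed. There
$Z=\frac12I$, and the space is only dense in a Hilbert space.

\section{Irreducible factors and the diffuse remainder}

A space is \emph{irreducible} if it has more than one point and its only cuts
are $0$ and $I$. A complete space is \emph{diffuse} if it has no irreducible
factor. A single point counts as diffuse. Call $P$ a \emph{Hilbert cut} if
$PX$ is isometric to a Hilbert space. The cuts of a Hilbert space are its
orthogonal projections. So every cut below a Hilbert cut is a Hilbert cut, and
the only irreducible Hilbert space is the line.

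The uniqueness of $H$ in the next statement is the theorem of \cite{FLS}. We
include its short deduction from Theorem~\ref{thm:two}.

\begin{theorem}[The de Rham decomposition of a complete space]\label{thm:derham}
Every complete metric space has a decomposition
\begin{equation}\label{eq:derham}
 X\cong H\times\bigoplus_{i\in I}(X_i,o_i)\times D,
\end{equation}
where $H$ is a Hilbert space, each $X_i$ is irreducible and not a line, and
$D$ is diffuse. The cuts onto $H$, onto the $X_i$ and onto $D$ are determined
by $X$, and they commute with every cut. The cuts orthogonal to $H$ form a
complete Boolean algebra. The decomposition of a product is the product of the
decompositions of its factors.
\end{theorem}
\begin{proof}
Take a maximal orthogonal family of nonzero Hilbert cuts, and let $E_H$ be its
least upper bound. It is a Hilbert cut by Lemma~\ref{lem:limit}(ii), and no
nonzero Hilbert cut lies below $I-E_H$.

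Apply Theorem~\ref{thm:two} to $E_H$ and an arbitrary cut $Q$. The product
$E(I-E_H)$ is a Hilbert cut below $I-E_H$, so it vanishes. Hence $E_H$ is the
identity on $EV$, where $Z=I-Q$ is then idempotent. Part (ii) of that theorem
gives $E=0$. So $E_H$ commutes with every cut. If $Q$ is a Hilbert cut, then
$Q(I-E_H)=0$. Thus $E_H$ is the largest Hilbert cut.

Let $\mathcal B$ be the set of cuts below $I-E_H$. The space $(I-E_H)X$ has no
nontrivial Hilbert factor, so these cuts commute by Theorem~\ref{thm:two}.
They form a Boolean algebra, which is complete by Lemma~\ref{lem:limit}(ii).
Every cut $Q$ is the sum of $QE_H$ and a member of $\mathcal B$, so it
commutes with $\mathcal B$. Let $(P_i)_{i\in I}$ be the atoms of $\mathcal B$,
let $E_A$ be their least upper bound, and put $E_D=I-E_H-E_A$. Each $P_iX$ is
irreducible and not a line. The factor $E_DX$ is diffuse, since no atom lies
below $E_D$. Lemma~\ref{lem:limit}(ii) gives \eqref{eq:derham}.

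Consider another such decomposition, with cuts $E_H'$, $P_j'$ and $E_D'$. We
have $E_H'\le E_H$. By irreducibility $P_j'E_H$ is $0$ or $P_j'$. The second
case would make $P_j'X$ a line, so $P_j'$ is an atom of $\mathcal B$. Since
$E_D'X$ is diffuse, $E_D'$ is orthogonal to $E_H$ and to every atom. Thus
$E_D'\le E_D$. Both systems sum to $I$, so they coincide.

Finally let $P$ be any cut. Each atom lies below $P$ or below $I-P$. The cuts
$PE_H$ and $PE_D$, together with the atoms below $P$, give a decomposition of
$PX$ of the form \eqref{eq:derham}. Uniqueness gives the last assertion.
\end{proof}

Diffuse spaces do occur. The basic example is the space $\mathcal M_c$ of
measurable subsets of $[0,c]$ modulo null sets, with the metric
$|S\mathbin\triangle S'|^{1/2}$. It is not locally compact, and it contains a
topological cube of every dimension. Every nontrivial diffuse space contains
such an example.

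\begin{corollary}[When the remainder disappears]\label{cor:nodiffuse}
If a complete space is locally compact or has finite topological dimension,
then $D$ is a point and $\dim H<\infty$ in \eqref{eq:derham}. In particular, a
compact metric space is the product of a unique finite or countable family of
irreducible spaces, and $\sum_i\diam(X_i)^2<\infty$.
\end{corollary}
\begin{proof}
Suppose $x\ne y$ in $D$, and put $v=x-y$ and $c=q(v)$. On the atomless Boolean
algebra of cuts of $D$, the function $m(P)=q(Pv)$ is a completely additive
measure, by Lemma~\ref{lem:limit}. Remove the least upper bound of its null
cuts. On the rest $m$ is strictly positive, so it is an atomless measure.
Hence there is an increasing family $R(t)$, $0\le t\le c$, with $m(R(t))=t$.
Boolean operations define $R(S)$ for each finite union $S$ of intervals, and
\[
 d\big(y+R(S)v,\;y+R(S')v\big)^2=m\big(R(S)\mathbin\triangle R(S')\big)
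 =|S\mathbin\triangle S'| .
\]
By completeness, $X$ contains a closed copy of $\mathcal M_c$. Each hypothesis
excludes this, and each also excludes a closed copy of $\ell^2$. A compact
space has $H=0$, and its squared diameter is $\sum_i\diam(X_i)^2$.
\end{proof}

\section{When the square determines the space}

The diffuse factor cannot be counted, so we measure it by its squared
diameter. The exhaustion argument below is of the kind used in Tarski's theory
of cardinal algebras \cite{Tarski}.

\begin{proposition}[Roots and cancellation for bounded spaces]\label{prop:bounded}
Let $A,B$ be bounded complete metric spaces. Suppose that $A^n\cong B^n$ for
some $n\ge1$, or that $A\times G\cong B\times G$ for some bounded complete
$G$. Then $A\cong B$.
\end{proposition}
\begin{proof}
A bounded complete space has $H=0$, so its cuts form a complete Boolean
algebra. Choose a maximal family of pairs $(P_\alpha,Q_\alpha)$ of nonzero
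cuts of $A$ and $B$, pairwise orthogonal on each side, with
$P_\alpha A\cong Q_\alpha B$. Since $\sum_\alpha\diam(P_\alpha A)^2<\infty$,
the pointed sum of these spaces does not depend on the base points. Call it
$C$. By Lemma~\ref{lem:limit}(ii),
\[
 A\cong C\times A',\qquad B\cong C\times B'.
\]
By maximality, $A'$ and $B'$ have no nontrivial factor in common up to
isometry.

For a bounded complete $X$, call a cut $P$ \emph{foreign} if $PX$ and $B'$ have
no nontrivial factor in common. The least upper bound $F$ of the foreign cuts
is foreign. Indeed, suppose $0\ne R\le F$ and $RX$ is isometric to a factor of
$B'$. Then $RP\ne0$ for some foreign $P$, and $RPX$ is a common factor of $PX$
and $B'$, which is impossible.

Put $\lambda(X)=\diam(FX)^2$. This is an isometry invariant. For any cut $P$,
the largest foreign cut of $PX$ is $FP$. Hence $\lambda$ is additive under
products, and either hypothesis gives $\lambda(A)=\lambda(B)$. On the other
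hand,
\[
 \lambda(A)=\lambda(C)+\diam(A')^2,\qquad \lambda(B)=\lambda(C).
\]
So $A'$ is a point. Interchanging $A$ and $B$ shows that $B'$ is a point too.
\end{proof}

For unbounded spaces the base points in \eqref{eq:derham} matter. It is not
enough to match the irreducible factors by isometry type, since the total
displacement of the base points must be square summable. We use K\"onig's
theorem: a bipartite multigraph, finite or infinite, in which every vertex has
the same finite positive degree has a perfect matching \cite{Konig}.

\begin{theorem}[Uniqueness of roots]\label{thm:roots}
Let $A,B$ be complete metric spaces with $A^n\cong B^n$ for some $n\ge1$. If
the diffuse factor of $A$ is bounded, then $A\cong B$. In particular this
holds when $A$ is compact, bounded, locally compact or of finite topological
dimension.
\end{theorem}
\begin{proof}
Write the decompositions \eqref{eq:derham} as
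\[
 A\cong H_A\times\bigoplus_{i\in I}(A_i,a_i)\times D_A,\qquad
 B\cong H_B\times\bigoplus_{j\in J}(B_j,b_j)\times D_B .
\]
Let $\phi:A^n\to B^n$ be an isometry. By Theorem~\ref{thm:derham} it induces
isometries $H_A^n\cong H_B^n$ and $D_A^n\cong D_B^n$. The first gives
$H_A\cong H_B$ by comparing dimensions. The second shows that $D_B$ is
bounded, and Proposition~\ref{prop:bounded} gives $D_A\cong D_B$.

The isometry also matches the irreducible factors bijectively. These are
indexed by $I\times\{1,\ldots,n\}$ and $J\times\{1,\ldots,n\}$. Regard each
matched pair as an edge $e$ between the corresponding $i\in I$ and $j\in J$.
The edge carries an isometry $\phi_e:A_i\to B_j$. The sum
\[
 \sum_e d(\phi_e(a_i),b_j)^2
\]
is finite, being at most the squared distance from the image of the base point
of $A^n$ to the base point of $B^n$. The multigraph is $n$-regular, so it has
a perfect matching. Along this matching the displacements are still square
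summable. The product of the corresponding $\phi_e$ is therefore an isometry of
$\bigoplus(A_i,a_i)$ onto $\bigoplus(B_j,b_j)$. The last assertion follows
from Corollary~\ref{cor:nodiffuse}.
\end{proof}

\section{Two convex sets with the same square}

For a diffuse space the factors are indexed by a measure space, and the
matching in the last proof would have to be measurable. Laczkovich used two
reflections and an irrational rotation to construct a $2$-regular bipartite
graph without a measurable perfect matching \cite{Laczkovich}. We encode that
mechanism in a metric. Since an isometry may move a factor by more than one
edge, we need the obstruction for all integrable displacements. It is the
integrality of the index on an $L^1$ full group, due to Le Ma\^itre
\cite{LeMaitre}. Fix an irrational $\theta\in(0,1)$ and put $\T=\R/\Z$.

\begin{lemma}[The mean displacement is an integer]\label{lem:index}
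Let $m:\T\to\Z$ be integrable. If $t\mapsto t+m(t)\theta$ is a bijection
between two sets of full measure, then $\int_\T m\,dt\in\Z$.
\end{lemma}
\begin{proof}
Discard the orbits of the rotation by $\theta$ that meet either exceptional
null set. For the remaining $t$, the map $p_t(n)=n+m(t+n\theta)$ is a
permutation of $\Z$. Put
\[
 F(t)=\sum_{n\in\Z}\big(\one_{\{n\le0\}}-\one_{\{p_t(n)\le0\}}\big).
\]
By rotation invariance, the sum of the absolute values of the terms has
integral $\int|m|$, and $\int F=\int m$. In particular $F$ is finite and
integer valued almost everywhere. Since $p_{t+\theta}(n)=p_t(n+1)-1$,
\[
 F(t+\theta)-F(t)=\sum_{n\in\Z}\big(\one_{\{n=1\}}-\one_{\{p_t(n)=1\}}\big)=0 .
\]
The rotation is ergodic, so $F$ is almost everywhere constant.
\end{proof}

Let $w(t)=2+\cos2\pi t$. For a measurable $\Omega\subset\T$, let $C(\Omega)$
consist of the measurable functions $u:\Omega\times\Z\to[0,1]$, modulo null
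sets, that are nonincreasing in $n$ and lie at finite distance from
$u_0(t,n)=\one_{\{n<0\}}$. The distance is
\[
 d(u,u')^2=\sum_{n\in\Z}\int_\Omega|u(t,n)-u'(t,n)|^2\,w(t+n\theta)\,dt .
\]
After translation by $-u_0$, this is a closed convex subset of a separable
Hilbert space.

\begin{theorem}[A complete counterexample to Ulam's implication]\label{thm:counter}
Put $\Omega_A=(0,\frac12)$ and $\Omega_B=(\frac\theta2,\frac\theta2+\frac12)$.
The closed convex sets $A=C(\Omega_A)$ and $B=C(\Omega_B)$ satisfy
\[
 A\times A\cong B\times B,\qquad A\not\cong B .
\]
\end{theorem}
\begin{proof}
\emph{The squares.} For disjoint sets,
$C(\Omega\cup\Omega')\cong C(\Omega)\times C(\Omega')$. For $k\in\Z$ the
formula
\[
 \tilde u(k\theta-t,\,-k-n)=1-u(t,n)
\]
preserves monotonicity. It preserves the weight because $w$ is even. It sends
$u_0$ to $\one_{\{n<1-k\}}$, which is at finite distance from $u_0$. Hence
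$C(\Omega)\cong C(k\theta-\Omega)$. Up to finite sets, the complement of
$\Omega_A$ is $-\Omega_A$, and that of $\Omega_B$ is $\theta-\Omega_B$. Thus
$A\times A\cong C(\T)\cong B\times B$.

\emph{Extreme points.} If $u\in C(\Omega)$, then $u^2$ and $2u-u^2$ also belong
to $C(\Omega)$, since $u(1-u)\le|u-u_0|$. Their midpoint is $u$. So the extreme
points are exactly the members with values in $\{0,1\}$. These are the
functions $u_x(t,n)=\one_{\{n<x(t)\}}$ with $x:\Omega\to\Z$ integrable. Write
$S(\Omega)$ for the set of extreme points. Its metric is
\[
 d(u_x,u_y)^2=\int_\Omega\rho_t(x(t),y(t))\,dt,\qquad
 \rho_t(a,b)=\sum_{\min(a,b)\le n<\max(a,b)}w(t+n\theta).
\]
Each $\rho_t$ is the path metric of a line graph on $\Z$ with positive edge
lengths. An isometry between convex subsets of Hilbert spaces preserves
midpoints, and hence extreme points. It therefore suffices to exclude an
isometry $S(\Omega_A)\to S(\Omega_B)$.

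\emph{The cuts of $S(\Omega)$.} Here $V$ is the linear span of the functions
$u_x-u_0$ in the Hilbert space. For a measurable $F\subset\Omega$,
multiplication by $\one_F(t)$ is a cut $P_F$. We claim that there are no
others.

Let $P$ be a cut. Put $e_{n,F}=\one_{F\times\{n\}}=u_{n+\one_F}-u_n$, where an
integer subscript denotes a constant function. The point $u_n+Pe_{n,F}$ is
some $u_z$. By orthogonality,
\[
 d(u_n,u_z)^2+d(u_z,u_{n+\one_F})^2=d(u_n,u_{n+\one_F})^2 .
\]
So $z(t)$ lies between $n$ and $n+\one_F(t)$ almost everywhere. This says that
$Pe_{n,F}=e_{n,F'}$ with $F'\subset F$. Write $Pe_{n,\Omega}=e_{n,F_n}$.
Additivity over $F$ and $\Omega\setminus F$ gives
$Pe_{n,F}=e_{n,F\cap F_n}$. The function
\[
 u_n+P(u_{n+2}-u_n)=u_n+e_{n,F_n}+e_{n+1,F_{n+1}}
\]
is nonincreasing in its integer variable, so $F_{n+1}\subset F_n$. The same
argument for $I-P$ gives the reverse inclusion. Thus all $F_n$ agree with one
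set $F$, modulo null sets. The $e_{n,F'}$ span a dense subspace of $V$, and $P$
is a contraction, so $P=P_F$.

\emph{An isometry acts fibre by fibre.} Suppose
$\phi:S(\Omega_A)\to S(\Omega_B)$ is an isometry, and write $u_{\phi x}$ for
the image of $u_x$. Conjugation of cuts is a Boolean isomorphism between the
two measure algebras. By von Neumann's realization theorem \cite{vN} it is
induced by a bimeasurable bijection $\tau$, between subsets of full measure in
$\Omega_A$ and $\Omega_B$, which preserves null sets in both directions. Let
$J>0$ be defined by $|\tau F|=\int_FJ\,dt$. The vectors $P_F(u_x-u_y)$ and
$P_{\tau F}(u_{\phi x}-u_{\phi y})$ have the same norm for every $F$. Hence,
for each pair $x,y$,
\begin{equation}\label{eq:fibre}
 \rho_t(x(t),y(t))=J(t)\,\rho_{\tau t}\big((\phi x)(\tau t),(\phi y)(\tau t)\big)
 \quad\text{for almost every }t .
\end{equation}

Use \eqref{eq:fibre} on the countable family consisting of the constants and
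their preimages under $\phi$. For almost every $t$, the map
$\psi_t(n)=(\phi n)(\tau t)$ is then a similarity from $(\Z,\rho_t)$ into
$(\Z,\rho_{\tau t})$. It is onto: if $\phi x$ is the constant $l$, then
\eqref{eq:fibre} for $x$ and the constant $n=x(t)$ gives $\psi_t(n)=l$. A
bijection of $\Z$ that preserves betweenness is a translation or a reflection.
So $\psi_t(n)=a(t)\pm n$, where $a(t)=(\phi0)(\tau t)$.

Compare the lengths of corresponding edges, using that $w$ is even. For all
$n$ we obtain $w(t+n\theta)=J(t)\,w(t'+n\theta)$, where
\[
 t'=\tau t+a(t)\theta\ \text{ for the sign }+,\qquad
 t'=\theta-\tau t-a(t)\theta\ \text{ for the sign }-.
\]
The multiples of $\theta$ are dense, so $w(t+\cdot)=J(t)\,w(t'+\cdot)$ on
$\T$. This forces $J(t)=1$ and $t'=t$. In particular $\tau$ preserves Lebesgue
measure. Therefore $a$ is integrable, because $\phi0$ is.

\emph{The parity obstruction.} Put $m=-a$ where the sign is $+$, and $m=a$
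where it is $-$. For almost every $t\in\Omega_A$, the point
$\pi(t)=t+m(t)\theta$ is one of the two points $\tau t$ and $\theta-\tau t$.
Let $\pi(-t)$ be the other one. Then
\[
 \pi(-t)=\theta-\pi(t)=-t+(1-m(t))\theta ,
\]
so we extend $m$ to $\T$ by $m(-t)=1-m(t)$. The pairs $\{t,-t\}$ partition $\T$
up to a null set, and so do the pairs $\{\tau t,\theta-\tau t\}$. Hence $\pi$
is a bijection between two sets of full measure. But
\[
 \int_\T m\,dt=\int_{\Omega_A}\big(m(t)+1-m(t)\big)\,dt=\tfrac12,
\]
which contradicts Lemma~\ref{lem:index}.
\end{proof}

The two sets are separable complete CAT(0) spaces, and their extreme points
give a second counterexample among closed subsets of Hilbert space. Thus the
boundedness hypothesis in Theorem~\ref{thm:roots} cannot be dropped for any
even $n$. The obstruction used here has order two. We do not decide whether
the hypothesis is needed for odd $n\ge3$.

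\end{document}
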